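\documentclass[10pt, a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{Example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Finf}{\mathrm{F}_\infty}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Solvable automatic groups are virtually abelian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
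\noindent
We prove that an elementary amenable group of type $\Finf$ either is virtually
nilpotent or has a super-polynomial Dehn function in some dimension, and that it
is combable only if it is virtually abelian. In particular, every solvable
automatic group is virtually abelian. More generally, in a combable group of
finite virtual cohomological dimension $h$, every elementary amenable subgroup
of Hirsch length $h$ is virtually abelian.

\medskip
\noindent\footnotesize \textbf{2020 Mathematics Subject Classification: 20F65, 20F16, 20F10, 20J06}\\
\emph{Key words and phrases:} automatic group, combing, solvable group,
metabelian group, higher Dehn function
\end{abstract}

\maketitle

\section{Introduction} \label{intro}

A finitely generated group $G$ is \emph{combable} if there are a constant
$\lambda$ and paths $p_g : \N \to G$, one for each $g \in G$, such that
\begin{align*}
p_g(0) &= 1, & d(p_g(t), p_g(t+1)) &\leq \lambda, \\
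p_g(t) &= g \ \text{ for } t \geq \lambda \ell(g) + \lambda, &
d(p_g(t), p_{g'}(t)) &\leq \lambda \, d(g,g').
\end{align*}
[Here $\ell$ is word length and $d(g,g') = \ell(g^{-1}g')$. We write
$x^y = y^{-1}xy$ and $[x,y] = x^{-1}y^{-1}xy$. For a subset $F$ of a group,
$\abs{F}$ is its cardinality, $F^m$ is the set of products of $m$ of its
elements, and $F$ is \emph{symmetric} when $F = F^{-1}$.]

Every automatic group is combable~\cite{ECHLPT}, as is every finitely generated
group quasi-isometric to a CAT(0) space. Finitely generated virtually abelian
groups are automatic. It is a long-standing question whether any other solvable
group is; see~\cite{GH}.

There are two standard tests. A combable group is of type $\Finf$, and its Dehn
function is at most quadratic~\cite{Alonso, ECHLPT}. Baumslag's metabelian group
\[
\Gamma \ = \ \langle \, a,s,t \mid [a,a^t]=1, \ [s,t]=1, \ a^s = aa^t \, \rangle
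\]
fails the second test, since Kassabov and Riley~\cite{KR} showed that its Dehn
function is exponential. The groups obtained by adding a relation $a^m=1$, with
$m \geq 2$, pass the second test~\cite{CT1} but fail the first~\cite{BNW}.
However, some solvable groups of exponential growth pass both. Examples are the
lattices in $\Sol_5(\mathbb{R})$~\cite{Gromov93} and the metabelian groups
$\Z[1/m]^2 \rtimes \Z^2$ of Cornulier and Tessera~\cite{CT1}. We will show that
all such groups fail an isoperimetric test in a higher dimension.

\emph{Higher Dehn functions} measure the cost of filling cycles. A group $G$ is
of \emph{type $\Finf$} if it acts freely and cellularly on a contractible
CW-complex $X$ with finitely many orbits of cells in each dimension. We always
take the $1$-skeleton of $X$ to be a Cayley graph of $G$. For an integral
cellular chain $c$, let $\norm{c}$ be the sum of the absolute values of its
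coefficients. For $k \geq 1$, the (homological) $k$-dimensional Dehn function is
\[
\delta_k(n) \ := \ \sup \left\{ \, \min_{\partial c = z} \norm{c} \ \middle| \
z \text{ is a $k$-cycle and } \norm{z} \leq n \, \right\}.
\]
So $\delta_1$ is the abelianised form of the usual Dehn function. Our lower
bounds concern the composites
\[
\Theta_1(n) \ := \ n, \qquad
\Theta_{k+1}(n) \ := \ \delta_k\big( (k+2) \, \Theta_k(n) \big),
\]
which bound the cost of filling a simplex of diameter $n$ one skeleton at a
time. As usual, $f \succeq g$ means that $g(n) \leq Cf(Cn+C)+Cn+C$ for some $C$
and all $n$.

Recall that the elementary amenable groups include all virtually solvable
groups. We prove three theorems.

\begin{thm} \label{automatic thm}
Every combable elementary amenable group is virtually abelian. In particular, a
finitely generated solvable group is automatic if and only if it is virtually
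abelian.
\end{thm}

\begin{thm} \label{Dehn thm}
Suppose $G$ is an elementary amenable group of type $\Finf$ that is not
virtually nilpotent, and let $h$ be its Hirsch length. Then
$\Theta_h(n) \succeq 2^n$. In particular, at least one of
$\delta_1, \ldots, \delta_{h-1}$ has no polynomial upper bound.
\end{thm}

Finitely generated virtually nilpotent groups are of type $\Finf$ and have
polynomially bounded Dehn functions in all dimensions; see~\cite{Riley, SW}. By
Theorem~\ref{Dehn thm}, they are the only elementary amenable groups with these
properties.

Both theorems will follow from the case $E=G$ of the third.

\begin{thm} \label{subgroup thm}
Suppose $G$ is a group of type $\Finf$ with finite virtual cohomological
dimension $h$, and $E$ is an elementary amenable subgroup of Hirsch length $h$.
\begin{enumerate}
\item If $E$ is not virtually nilpotent, then $G$ satisfies
$\Theta_h(n) \succeq 2^n$.
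\item If $G$ is combable, then $E$ is virtually abelian.
\end{enumerate}
\end{thm}

For instance, an automatic group of cohomological dimension three cannot contain
the integral Heisenberg group or a lattice in $\Sol_3(\mathbb{R})$. Also, the
virtual cohomological dimension of $\SL_m(\Z)$ is the Hirsch length of its upper
unitriangular subgroup~\cite{BS}. So we recover the theorem of Epstein and
Thurston~\cite[Chapter~10]{ECHLPT} that $\SL_m(\Z)$ is not combable when
$m \geq 3$.

The proofs are by counting, and do not exhibit any particular cycle that is hard
to fill. Suppose $F \subseteq G$ is a large finite set of small diameter that
is, in a weak sense, almost a normal subgroup. A maximal packing by translates
of $F$ gives a net of density at most $1/\abs{F}$. Moving each vertex to a
nearby net point makes a coarse copy of $X$ out of very few simplices. For
cohomological reasons, the fillings of those of dimension $h$ must cover a
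positive proportion of the $h$-cells of $X$. So some filling is large.

\medskip

\emph{Background.} Automatic nilpotent groups are virtually
abelian~\cite[Chapter~8]{ECHLPT}, and various nilpotent groups are known not to
be combable~\cite{Burillo, ECHLPT}. Polycyclic subgroups of \emph{bi}automatic
groups are virtually abelian~\cite{GS}, and so are solvable biautomatic
groups~\cite{Romankov}. For automatic groups, Groves and Hermiller~\cite{GH}
singled out a class of nilpotent-by-abelian groups that would have to be
understood, and showed that its nilpotent-by-cyclic members have exponential
Dehn function. As far as we know, Theorem~\ref{automatic thm} is new even for
polycyclic groups and for metabelian groups.

The usual Dehn function of a polycyclic group is either polynomially bounded or
exponential~\cite{CT2}. For lattices in $\Sol_{2m+1}(\mathbb{R})$, the super-polynomial behaviour
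predicted by Theorem~\ref{Dehn thm} is known to occur in dimension $m$;
see~\cite{Gromov93, Young}. When $h=2$, Theorem~\ref{subgroup thm} goes back to
Gersten's work~\cite{Gersten} on Baumslag--Solitar subgroups. Hanlon and
Mart\'inez-Pedroza~\cite{HMP} compare the top-dimensional Dehn function of a
group with those of its subgroups.

We borrow several ideas. Testing combability with higher isoperimetric
inequalities is due to Epstein and Thurston, and Lemma~\ref{cone lemma} is a
version of their estimate. Quantitative comparisons between cellular chains and
the standard resolution appear in~\cite{JR, Meyer}. Replacing a fundamental
cycle by a sparse one is in the spirit of Gromov~\cite{Gromov82}. The counting
in Proposition~\ref{net prop} is an instance of the mass-transport
principle~\cite{BLPS}.

\medskip

\emph{Plan of the article.} Section~\ref{nets} proves the counting inequality.
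In Section~\ref{exponential} we find sets $F$ of exponential size to which it
applies, and deduce Theorem~\ref{Dehn thm}. In Section~\ref{combable} we compare
the inequality with the fillings provided by a combing, and deduce
Theorem~\ref{automatic thm}.

\section{A filling lower bound via sparse nets} \label{nets}

In this section $G$ is a group of type $\Finf$, the complex $X$ is as above, and
$C_*(X)$ is its integral cellular chain complex.

For a group $\Lambda$, let $S_*(\Lambda)$ be the standard free resolution of
$\Z$. So $S_k(\Lambda)$ has a $\Z$-basis consisting of the \emph{simplices}
$(g_0, \ldots, g_k) \in \Lambda \times \cdots \times \Lambda$, and $\Lambda$
acts by left multiplication. Any map $\pi : \Lambda \to \Lambda$ induces a chain
map $\pi_*$ of $S_*(\Lambda)$. For two such maps $\pi$ and $\pi'$, the
\emph{prism operator}
\[
P(g_0, \ldots, g_k) \ := \ \sum_{i=0}^k (-1)^i
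\big( \pi(g_0), \ldots, \pi(g_i), \pi'(g_i), \ldots, \pi'(g_k) \big)
\]
satisfies $\partial P + P \partial = \pi'_* - \pi_*$.

A \emph{realisation} is a $G$-equivariant chain map $\phi : S_*(G) \to C_*(X)$
that sends each $0$-simplex $(g)$ to the vertex $g$. Realisations are built by
induction on dimension. For each simplex $\sigma = (1, g_1, \ldots, g_k)$, one
chooses any chain $\phi(\sigma)$ with boundary $\phi(\partial \sigma)$, and then
one extends equivariantly. Define
\[
\Delta^{\phi}_k(n) \ := \ \max \left\{ \, \norm{\phi(\sigma)} \ \middle| \
\sigma \text{ is a $k$-simplex of diameter at most } n \, \right\}.
\]
This is finite, as there are only finitely many orbits of such simplices.

\begin{lemma} \label{Theta lemma}
There is a realisation $\phi$ with $\Delta^{\phi}_k \leq \Theta_k$ for all
$k \geq 1$.
\end{lemma}

\begin{proof}
Choose geodesics for the $1$-simplices, and fillings of least norm in higher
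dimensions. Then $\Delta_1^\phi(n) \leq n$. A $(k+1)$-simplex has $k+2$ faces,
so $\Delta^\phi_{k+1}(n) \leq \delta_k\big((k+2)\Delta^\phi_k(n)\big)$.
\end{proof}

We say that a subgroup $\Lambda \leq G$ has \emph{full dimension $h$} if
$\Lambda$ is of type $\Finf$ and lies in a finite-index subgroup $G_0$ of $G$
with
\[
1 \ \leq \ h \ = \ \cd \Lambda \ = \ \cd G_0 \ < \ \infty.
\]
Such a $\Lambda$ is torsion-free, and its finite-index subgroups also have full
dimension. Let $Y$ be a contractible free $\Lambda$-complex with finitely many
orbits of cells in each dimension.

\begin{lemma} \label{cocycle lemma}
Suppose $\Lambda$ has full dimension $h$ in $G$, and $j : C_*(Y) \to C_*(X)$ is
a $\Lambda$-equivariant chain map preserving augmentations. Then there is a
finitely supported cocycle $\omega : C_h(X) \to \Z$ such that $\omega j$ is not
the coboundary of any finitely supported cochain on $Y$.
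\end{lemma}

\begin{proof}
We have $H^h(\Lambda; \Z\Lambda) \neq 0$ by \cite[VIII.6.7]{Brown}. Let $M$ be
the $G_0$-module coinduced from $\Z\Lambda$, and let $M'$ be a free
$\Z G_0$-module that maps onto $M$. As $\cd G_0 = h$, the map
\[
H^h(G_0; M') \ \to \ H^h(G_0; M) \ \cong \ H^h(\Lambda; \Z\Lambda)
\]
is onto. The isomorphism here is Shapiro's, which is restriction to $\Lambda$
followed by a change of coefficients. So this surjection factors through the
restriction $H^h(G_0; M') \to H^h(\Lambda; M')$, which is therefore non-zero.

The cohomology of a group of type $\Finf$ commutes with direct sums of
coefficients. It follows that the restriction
\[
H^h(G_0; \Z G_0) \ \to \ H^h(\Lambda; \Z G_0) \ = \
\bigoplus_{\Lambda g \, \in \, \Lambda \backslash G_0} H^h(\Lambda; \Z[\Lambda g])
\]
has a non-zero component, at $\Lambda g$ say. Compute the two sides using the
resolutions $C_*(X)$ and $C_*(Y)$, so that restriction is induced by $j$. Taking
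the coefficient of $g$ identifies $\mathrm{Hom}_{G_0}(C_*(X), \Z G_0)$ with the
finitely supported cochains on $X$, and
$\mathrm{Hom}_{\Lambda}(C_*(Y), \Z[\Lambda g])$ with the finitely supported
cochains on $Y$; see~\cite[VIII.7.4]{Brown}. Under these identifications our
non-zero component is induced by $\omega \mapsto \omega j$.
\end{proof}

We will choose our net at random, by the familiar greedy procedure.

\begin{lemma} \label{random net}
Suppose $F$ is a non-empty finite symmetric subset of a countable group
$\Lambda$. There is a random subset $\Sigma \subseteq \Lambda$, whose law is
invariant under left translation, such that almost surely
\begin{enumerate}
\item the sets $sF$, for $s \in \Sigma$, are pairwise disjoint, and
\item $gF^2$ meets $\Sigma$ for every $g \in \Lambda$.
\end{enumerate}
Moreover, $\Prob(1 \in \Sigma) \leq 1/\abs{F}$.
\end{lemma}

\begin{proof}
Join distinct elements $g$ and $g'$ by an edge when $gF$ meets $g'F$, that is,
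when $g' \in gF^2$. This graph is left-invariant and has degree at most
$\abs{F}^2$. Give its vertices independent labels, uniformly distributed in
$[0,1]$. The expected number of paths of length $l$ that start at a given vertex
and have decreasing labels is at most $\abs{F}^{2l}/(l+1)!$, which tends to
zero. So almost surely the labels are distinct and only finitely many decreasing
paths start at each vertex.

We can therefore define $\Sigma$ recursively by the rule that $g \in \Sigma$ if
and only if no neighbour of $g$ with a smaller label is in $\Sigma$. The law of
$\Sigma$ is invariant. No two elements of $\Sigma$ are adjacent, and every other
vertex has a neighbour in $\Sigma$. This gives (1) and (2).

Finally, $1 \in sF$ for all $s \in F$, so at most one element of $F$ lies in
$\Sigma$. By invariance, $\abs{F} \, \Prob(1 \in \Sigma) \leq 1$.
\end{proof}

Here is the inequality on which all our results rest.

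\begin{prop} \label{net prop}
Suppose $\Lambda$ has full dimension $h$ in $G$, and $\phi$ is a realisation.
There are a non-empty finite set $B \subseteq \Lambda$ and a positive integer
$C$ with the following property. If $n \geq 1$ and $F$ is a non-empty symmetric
subset of $\Lambda$ whose elements have word length at most $n$ in $\Lambda$,
then
\[
\abs{F} \ \leq \ C \left( \frac{\abs{F^2 B F^3}}{\abs{F}} \right)^{h}
\Delta^{\phi}_h(Cn).
\]
\end{prop}

\begin{proof}
Fix a $\Lambda$-equivariant chain map
$\iota : C_*(Y) \to S_*(\Lambda) \subseteq S_*(G)$ preserving augmentations. Let
$\omega$ be the cocycle given by Lemma~\ref{cocycle lemma} for $j = \phi\iota$.
As $Y$ has finitely many orbits of $h$-cells, there is a non-empty finite set
$B \subseteq \Lambda$ such that $g_0^{-1} g_i \in B$ for all $i$, whenever a
simplex $(g_0, \ldots, g_h)$ occurs in the image under $\iota$ of an $h$-cell.

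Given $F$, set $A := F^2BF^2$, and let $\mathcal{T}$ be the set of simplices
$(1, a_1, \ldots, a_h)$ with all $a_i \in A$. Suppose $\Sigma$ satisfies (1) and
(2) of Lemma~\ref{random net}. We claim that
\begin{equation} \label{claim}
\text{there are $g \in \Lambda$ and $\tau \in \mathcal{T}$ such that
$g\tau \subseteq \Sigma$ and $\omega\phi(g\tau) \neq 0$.}
\end{equation}
Here $g\tau \subseteq \Sigma$ means that all the vertices of $g\tau$ lie in
$\Sigma$.

To prove this, choose $\pi : \Lambda \to \Sigma$ with $\pi(g) \in gF^2$ for all
$g$. Let $P$ be the prism operator from the identity to $\pi$. Since $\omega$ is
a cocycle and $\phi$ and $\iota$ are chain maps,
\begin{equation} \label{homotopy}
\omega\phi\pi_*\iota \ - \ \omega\phi\iota \ = \ (\omega\phi P\iota)\,\partial
\qquad \text{on } C_h(Y).
\end{equation}
The cochain $\omega\phi P\iota$ on $C_{h-1}(Y)$ is finitely supported. Indeed,
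let $e$ be one of finitely many orbit representatives of the $(h-1)$-cells of
$Y$. There is a finite set $V \subseteq \Lambda$ such that, for all
$g \in \Lambda$, the simplices of $P\iota(ge)$ have their vertices in $gV$. So
there is a finite set $W$ of cells of $X$ such that $\phi P \iota(ge)$ is
supported in $gW$ for all $g$. As the action on $X$ is free, $gW$ meets
$\supp \omega$ for only finitely many $g$.

By~\eqref{homotopy} and the choice of $\omega$, it follows that
$\omega\phi\pi_*\iota \neq 0$. So $\omega\phi$ is non-zero on some simplex
$(\pi(g_0), \ldots, \pi(g_h))$ for which all $g_0^{-1}g_i$ lie in $B$. The
vertices of this simplex are in $\Sigma$, and $\pi(g_0)^{-1}\pi(g_i) \in A$ for
all $i$. This proves~\eqref{claim}.

Now let $\Sigma$ be random. Every $\tau \in \mathcal{T}$ has diameter at most
$Cn$ in $G$, for a constant $C$ independent of $F$ and $n$. Enlarge $C$ so that
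$C \geq \abs{\supp \omega}$. For each $\tau$, the number of $g$ with
$\omega(g\phi(\tau)) \neq 0$ is at most
$\abs{\supp\omega} \norm{\phi(\tau)} \leq C\Delta^\phi_h(Cn)$, because at most
one $g$ carries a given cell to another given cell. Also
$\Prob(g\tau \subseteq \Sigma) = \Prob(\tau \subseteq \Sigma)$. Since
\eqref{claim} holds almost surely, the union bound gives
\begin{equation} \label{union bound}
1 \ \leq \ C\Delta^\phi_h(Cn) \sum_{\tau \in \mathcal{T}} \Prob(\tau \subseteq \Sigma).
\end{equation}

The sum in~\eqref{union bound} is the expected number of $\tau \in \mathcal{T}$
with $\tau \subseteq \Sigma$. That number is zero if $1 \notin \Sigma$, and is
$\abs{\Sigma \cap A}^h$ otherwise. The sets $sF$, for $s \in \Sigma \cap A$, are
disjoint subsets of $AF$, so $\abs{\Sigma \cap A} \leq \abs{AF}/\abs{F}$. Hence
the sum is at most $\abs{F}^{-1} (\abs{AF}/\abs{F})^h$, and the result follows.
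\end{proof}

\begin{Example} \label{BS example}
Suppose $\cd G = 2$ and $G$ contains
$\Lambda = \langle \, a,t \mid a^t = a^2 \, \rangle$. Let
$F = \{ a^i \mid \abs{i} \leq 2^n \}$. Binary expansion shows that the elements
of $F$ have length $O(n)$. Each $b \in \Lambda$ acts on the normal subgroup
$\Z[1/2]$ as multiplication by a power of $2$, so $F^2bF^3$ has $O(2^n)$
elements. Proposition~\ref{net prop} and Lemma~\ref{Theta lemma} then give
$\delta_1(n) \succeq 2^n$. This recovers Gersten's lower bound without drawing a
van Kampen diagram.
\end{Example}

\section{An exponential lower bound from solvable subgroups} \label{exponential}

In Example~\ref{BS example} we took $F$ to be an interval in an exponentially
distorted cyclic subgroup. A solvable group of exponential growth need not have
such a subgroup, so in general we will find $F$ by the pigeonhole principle.

Until the end of the proof of Proposition~\ref{exp prop}, we assume that
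\begin{itemize}
\item $\Lambda$ has full dimension $h$ in a group $G$ of type $\Finf$,
\item $N$ is a nilpotent normal subgroup of $\Lambda$, and
\item $L = \langle z_1, \ldots, z_q \rangle$ is a subgroup of $\Lambda$ that has
exponential growth and satisfies $[L,L] \leq N$.
\end{itemize}
Since $\cd N \leq h$, the group $N$ is torsion-free and has finite Hirsch
length. Here $\ell$ will denote word length in $\Lambda$, with respect to a
finite generating set that includes $z_1, \ldots, z_q$.

Let $R \subseteq N$ be the finite symmetric set of commutators
$[z_i^{\pm 1}, z_j^{\pm 1}]$. Define $\Omega_n$ to be the set of $g \in \Lambda$
such that $\ell(g) \leq n$ and $g$ is a product of at most $n^2$ conjugates
$y^u$, with $y \in R$ and $\ell(u) \leq n$. These sets are symmetric, contain
$1$, increase with $n$, and satisfy
\begin{equation} \label{conjugation}
b^{-1} \Omega_n b \ \subseteq \ \Omega_{n + 2\ell(b)} \qquad (b \in \Lambda).
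\end{equation}
The next two lemmas show that $\Omega_n$ is large, but that its powers grow
slowly.

\begin{lemma} \label{large}
There is $\alpha>0$ such that $\abs{\Omega_n} \geq 2^{\alpha n}$ for all
sufficiently large $n$.
\end{lemma}

\begin{proof}
Let $r = \lfloor n/2 \rfloor$. For some $c>0$, at least $2^{cr}$ elements of $L$
are represented by words of length at most $r$ in $z_1, \ldots, z_q$. Choose one
such word for each. At least $2^{cr}/(2r+1)^q$ of the chosen words have the same
vector of exponent sums. Fix one of these, $w_0$, and let $w$ range over them.
The words $w_0^{-1}w$ represent distinct elements, have length at most $n$, and
have all exponent sums zero.

It is enough to show that such a word represents an element of $\Omega_n$.
Sorting its letters by index takes at most $n^2$ transpositions of adjacent
letters, and results in a freely trivial word. Each transposition splits off one
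conjugate of the permitted form, as $uxx'v = ux'xv \, [x,x']^v$.
\end{proof}

\begin{lemma} \label{slow}
There is $\beta>0$ such that $\abs{(\Omega_n)^m} \leq (m2^n)^{\beta}$ for all
$m,n \geq 1$.
\end{lemma}

\begin{proof}
We use the rational Mal'cev completion of $N$; see~\cite[Chapter~2]{LR}. It
allows us to regard $N$ as a group of upper unitriangular $\nu \times \nu$
rational matrices, in such a way that each automorphism of $N$ induces a linear
automorphism of the $\Q$-span $\mathfrak{n}$ of $\log N$.

The generators of $\Lambda$ and their inverses act on $\mathfrak{n}$ by finitely
many rational matrices, and $\exp$ is a polynomial map on $\mathfrak{n}$ with
rational coefficients. So there is an integer $D \geq 2$ with the following
property. If $n \geq 1$, $y \in R$ and $\ell(u) \leq n$, then $y^u = I + U$,
where $U$ is strictly upper triangular and its entries lie in $D^{-n}\Z$ and
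have absolute value at most $D^n$.

An element of $(\Omega_n)^m$ is a product of at most $M := mn^2$ such matrices
$I+U_i$. Expand this product. Any product of $\nu$ of the $U_i$ vanishes, so we
get a sum of at most $(M+1)^\nu$ terms, each a product of fewer than $\nu$ of
the $U_i$. The entries of the sum therefore lie in $D^{-n\nu}\Z$ and have
absolute value at most $(M+1)^\nu (\nu D^n)^\nu$. The number of such matrices is
at most
\[
\left( 2 (mn^2+1)^\nu \nu^\nu D^{2n\nu} + 1 \right)^{\nu^2},
\]
which is at most $(m2^n)^\beta$ for a suitable $\beta$.
\end{proof}

\begin{prop} \label{exp prop}
Under the assumptions above, $\Delta^{\phi}_h(n) \succeq 2^n$ for every
realisation $\phi$.
\end{prop}

\begin{proof}
Take $B$ and $C$ from Proposition~\ref{net prop}, and let
$\rho := 2\max_{b \in B} \ell(b)$. Fix an integer $J \geq 4h\beta/\alpha$. For
$n$ large and $0 \leq j \leq J$, define
\[
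F_j \ := \ \left( \Omega_{n+j\rho} \right)^{5^j}.
\]
These sets are symmetric and contain $\Omega_n$. By~\eqref{conjugation}, for
$b \in B$ and $j<J$,
\[
F_j^2 \, b \, F_j^3 \ = \ b \, (b^{-1}F_jb)^2 F_j^3 \ \subseteq \ b \, F_{j+1}.
\]
So $\abs{F_j^2BF_j^3} \leq \abs{B}\abs{F_{j+1}}$.

By Lemma~\ref{slow},
$\abs{F_J} \leq (5^J 2^{n+J\rho})^\beta \leq 2^{2\beta n}$ once $n$ is large.
Hence there is some $j<J$ for which
$\abs{F_{j+1}} \leq 2^{2\beta n/J} \abs{F_j}$. For $F := F_j$ we then have
\[
\left( \frac{\abs{F^2BF^3}}{\abs{F}} \right)^h \ \leq \
\abs{B}^h 2^{2h\beta n/J} \ \leq \ \abs{B}^h 2^{\alpha n/2},
\]
whereas $\abs{F} \geq 2^{\alpha n}$ by Lemma~\ref{large}. The elements of $F$
have length at most $5^J(n+J\rho)$. So Proposition~\ref{net prop} gives
\[
\Delta^\phi_h\left( C \, 5^J(n+J\rho) \right) \ \geq \
\frac{2^{\alpha n/2}}{C\abs{B}^h}
\]
for all large $n$. As $J$ does not depend on $n$, this completes the proof.
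\end{proof}

To apply Proposition~\ref{exp prop} we need the following known results on the
structure of elementary amenable groups.
\begin{itemize}
\item[(a)] A torsion-free elementary amenable group of finite Hirsch length is
virtually solvable (Hillman and Linnell~\cite{HL}). It has a finite-index
subgroup with nilpotent derived subgroup (Mal'cev; see~\cite[Section~5.2]{LR}).
\item[(b)] The homological dimension of a solvable group is at least its Hirsch
length (Stammbach~\cite{Stammbach}). A solvable group whose homological and
cohomological dimensions are finite and equal is constructible, and so of type
$\Finf$ (Kropholler~\cite{K86}).
\item[(c)] An elementary amenable group of type $\Finf$ has finite virtual
cohomological dimension, equal to its Hirsch length (Kropholler~\cite{K93}; see
also~\cite{KMN}).
\item[(d)] A finitely generated solvable group is virtually nilpotent or has
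exponential growth (Milnor~\cite{Milnor} and Wolf~\cite{Wolf}).
\end{itemize}

\begin{lemma} \label{reduction}
Suppose $G$, $E$ and $h$ are as in Theorem~\ref{subgroup thm}, and $h \geq 1$.
Then $E$ has a finite-index subgroup $\Lambda$ that has full dimension $h$ in
$G$ and has nilpotent derived subgroup. If $E$ is not virtually nilpotent, then
$\Delta_h^\phi(n) \succeq 2^n$ for every realisation $\phi$.
\end{lemma}

\begin{proof}
Let $G_0$ be a finite-index subgroup of $G$ with $\cd G_0 = h$. It is
torsion-free. By~(a), $E \cap G_0$ has a finite-index subgroup $\Lambda$ with
$[\Lambda,\Lambda]$ nilpotent. The Hirsch length of $\Lambda$ is $h$, and
$\cd \Lambda \leq h$. So, by~(b), the homological and cohomological dimensions
of $\Lambda$ both equal $h$, and $\Lambda$ is of type $\Finf$. That is,
$\Lambda$ has full dimension.

If $E$ is not virtually nilpotent, then $\Lambda$ has exponential growth by~(d).
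So Proposition~\ref{exp prop} applies with $L = \Lambda$ and
$N = [\Lambda,\Lambda]$.
\end{proof}

When $h=0$ the group $G$ is finite and there is nothing to prove in
Theorem~\ref{subgroup thm}. So Lemmas~\ref{Theta lemma} and~\ref{reduction}
establish Theorem~\ref{subgroup thm}(1). By~(c), we may take $E=G$ to obtain the
bound in Theorem~\ref{Dehn thm}. The last sentence of that theorem follows
because a composite of polynomially bounded functions is polynomially bounded.

\section{A polynomial upper bound for combable groups} \label{combable}

In this section $G$ is a combable group, and so is of type $\Finf$. Word lengths
are measured in $G$ unless we say otherwise. Fix representatives for the orbits
of cells of $X$. We say that a chain \emph{lies within distance $r$} if each of
its cells is $ge$, for some representative $e$ and some $g$ with
$\ell(g) \leq r$.

\begin{lemma} \label{cone lemma}
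For each $k \geq 1$ there is a constant $C$ such that, for all $r \geq 1$, every
$k$-cycle $z$ lying within distance $r$ is the boundary of a chain $c$ that lies
within distance $Cr$ and satisfies $\norm{c} \leq Cr\norm{z}$.
\end{lemma}

\begin{proof}
The boundary of a constant simplex $(g, \ldots, g)$ of positive dimension is
either zero or another constant simplex of positive dimension. So there is a
realisation $\psi$ that vanishes on all such simplices. Fix an equivariant chain
map $\iota : C_*(X) \to S_*(G)$ preserving augmentations, and an equivariant
chain homotopy $K$ with $\psi\iota - \mathrm{id} = \partial K + K\partial$.

The cycle $\iota z$ is a sum of $O(\norm{z})$ signed simplices. These have
bounded diameter, and their vertices have length $O(r)$. Define
$\pi_t(g) := p_g(t)$. Then $\pi_0$ is constant, and for some $T = O(r)$ the map
$\pi_T$ fixes all the vertices of $\iota z$. Let $P_t$ be the prism operator
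from $\pi_t$ to $\pi_{t+1}$, and define
\[
c \ := \ \sum_{t=0}^{T-1} \psi P_t \iota z \ - \ Kz.
\]
Then
\[
\partial c \ = \ \psi (\pi_T)_* \iota z - \psi (\pi_0)_* \iota z - \partial Kz
\ = \ \psi\iota z - \partial Kz \ = \ z.
\]

By the definition of a combing, the simplices of $P_t\iota z$ have diameter
bounded independently of $t$, $r$ and $z$, and their vertices have length at
most $\lambda T$. There are finitely many orbits of simplices of bounded
diameter. So each $\psi P_t\iota z$ has norm $O(\norm{z})$ and lies within
distance $O(r)$. The same is true of $Kz$, by equivariance. The estimates for
$c$ follow.
\end{proof}

\begin{prop} \label{combable prop}
A combable group has a realisation $\phi$ such that $\Delta^\phi_k(n) = O(n^k)$
for each $k \geq 1$.
\end{prop}

\begin{proof}
We arrange, by induction on $k$, that if $\sigma = (1, g_1, \ldots, g_k)$ has
diameter at most $n$ and $n \geq 1$, then $\phi(\sigma)$ has norm $O(n^k)$ and
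lies within distance $O(n)$. For $k=1$, use geodesics.

Suppose $k \geq 2$, and let $n$ be the larger of $1$ and the diameter of
$\sigma$. Each face of $\sigma$ is the translate, by $1$ or $g_1$, of a simplex
with first vertex $1$ and diameter at most $n$. So the $(k-1)$-cycle
$\phi(\partial\sigma)$ has norm $O(n^{k-1})$ and lies within distance $O(n)$.
Let $\phi(\sigma)$ be the filling given by Lemma~\ref{cone lemma}.
\end{proof}

We can now prove Theorem~\ref{subgroup thm}(2). Assume $h \geq 1$, and take
$\phi$ from Proposition~\ref{combable prop}. Since $\Delta_h^\phi$ is
polynomially bounded, Lemma~\ref{reduction} shows that $E$ is virtually
nilpotent, and so has a finite-index nilpotent subgroup $\Lambda$ of full
dimension in $G$.

Let $r_i$ be the torsion-free rank of the $i$-th quotient in the lower central
series of $\Lambda$. Then $h = \sum_i r_i$. By the theorem of Bass~\cite{Bass}
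and Guivarc'h~\cite{Guivarch}, the ball of radius $n \geq 1$ in $\Lambda$ has
cardinality between two positive multiples of $n^Q$, where $Q = \sum_i i\,r_i$.
Apply Proposition~\ref{net prop} with $F$ equal to this ball. As $F^2BF^3$ lies
in the ball of radius $5n+O(1)$ in $\Lambda$, the ratio $\abs{F^2BF^3}/\abs{F}$
is bounded. Therefore
\[
n^Q \ = \ O\big( \Delta_h^\phi(Cn) \big) \ = \ O(n^h).
\]
So $Q \leq h$, which forces $r_i = 0$ for all $i \geq 2$. Thus
$[\Lambda,\Lambda]$ is finite. As $\Lambda$ is torsion-free, it is abelian. This
completes the proof of Theorem~\ref{subgroup thm}.

Theorem~\ref{automatic thm} follows. A combable elementary amenable group $G$ is
of type $\Finf$, so by~(c) we may apply Theorem~\ref{subgroup thm}(2) with
$E=G$.

\medskip

Proposition~\ref{exp prop} does not require $\Lambda$ to be solvable, and so it
also restricts the normal subgroups of combable groups.

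\begin{cor} \label{normal cor}
Suppose a combable group $G$ has finite virtual cohomological dimension and has
a normal subgroup $A \cong \Z^m$. Then every $g \in G$ acts on $A$ by a matrix
whose eigenvalues are all roots of unity.
\end{cor}

\begin{proof}
Suppose not. Let $\Lambda$ be a torsion-free finite-index subgroup of $G$, let
$N = A \cap \Lambda$, and let $L$ be generated by $N$ and a positive power of
$g$ that lies in $\Lambda$. Then $[L,L] \leq N$ and $L$ is not virtually
nilpotent, so $L$ has exponential growth by~(d). Propositions~\ref{exp prop}
and~\ref{combable prop} now contradict each other.
\end{proof}

\begin{remark}
The proof of Lemma~\ref{Theta lemma} only fills boundaries of simplices. By
filling these with discs rather than chains, one obtains
Theorems~\ref{Dehn thm} and~\ref{subgroup thm}(1) also for the homotopical
higher Dehn functions of~\cite{BBFS}.

Our method bounds only the composite $\Theta_h$. This rules out polynomial, and
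even quasi-polynomial, bounds in all dimensions at once. It does not locate the
first dimension in which polynomial bounds fail, and we have not shown that any
single $\delta_k$ grows as fast as $2^{n^\varepsilon}$ for some
$\varepsilon>0$. Nor do we know whether Theorem~\ref{automatic thm} extends to
all amenable groups.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Alonso} J.~M. Alonso, Combings of groups, in \emph{Algorithms and
classification in combinatorial group theory}, MSRI Publ. 23, Springer, 1992,
165--178.

\bibitem{BNW} L.~Bartholdi, M.~Neuhauser and W.~Woess, Horocyclic products of
trees, \emph{J. Eur. Math. Soc.} 10 (2008), 771--816.

\bibitem{Bass} H.~Bass, The degree of polynomial growth of finitely generated
nilpotent groups, \emph{Proc. London Math. Soc. (3)} 25 (1972), 603--614.

\bibitem{BLPS} I.~Benjamini, R.~Lyons, Y.~Peres and O.~Schramm, Group-invariant
percolation on graphs, \emph{Geom. Funct. Anal.} 9 (1999), 29--66.

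\bibitem{BS} A.~Borel and J.-P. Serre, Corners and arithmetic groups,
\emph{Comment. Math. Helv.} 48 (1973), 436--491.

\bibitem{BBFS} N.~Brady, M.~R. Bridson, M.~Forester and K.~Shankar, Snowflake
groups, Perron--Frobenius eigenvalues and isoperimetric spectra, \emph{Geom.
Topol.} 13 (2009), 141--187.

\bibitem{Brown} K.~S. Brown, \emph{Cohomology of groups}, Graduate Texts in
Mathematics 87, Springer, 1982.

\bibitem{Burillo} J.~Burillo, Lower bounds of isoperimetric functions for
nilpotent groups, in \emph{Geometric and computational perspectives on infinite
groups}, DIMACS Ser. 25, Amer. Math. Soc., 1996, 1--8.

\bibitem{CT1} Y.~de Cornulier and R.~Tessera, Metabelian groups with quadratic
Dehn function and Baumslag--Solitar groups, \emph{Confluentes Math.} 2 (2010),
431--443.

\bibitem{CT2} Y.~Cornulier and R.~Tessera, Geometric presentations of Lie groups
and their Dehn functions, \emph{Publ. Math. IH\'ES} 125 (2017), 79--219.

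\bibitem{ECHLPT} D.~B.~A. Epstein, J.~W. Cannon, D.~F. Holt, S.~V.~F. Levy,
M.~S. Paterson and W.~P. Thurston, \emph{Word processing in groups}, Jones and
Bartlett, 1992.

\bibitem{Gersten} S.~M. Gersten, Dehn functions and $l_1$-norms of finite
presentations, in \emph{Algorithms and classification in combinatorial group
theory}, MSRI Publ. 23, Springer, 1992, 195--224.

\bibitem{GS} S.~M. Gersten and H.~B. Short, Rational subgroups of biautomatic
groups, \emph{Ann. of Math. (2)} 134 (1991), 125--158.

\bibitem{Gromov82} M.~Gromov, Volume and bounded cohomology, \emph{Publ. Math.
IH\'ES} 56 (1982), 5--99.

\bibitem{Gromov93} M.~Gromov, \emph{Asymptotic invariants of infinite groups},
London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem{GH} J.~R.~J. Groves and S.~M. Hermiller, Isoperimetric inequalities for
soluble groups, \emph{Geom. Dedicata} 88 (2001), 239--254.

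\bibitem{Guivarch} Y.~Guivarc'h, Croissance polynomiale et p\'eriodes des
fonctions harmoniques, \emph{Bull. Soc. Math. France} 101 (1973), 333--379.

\bibitem{HMP} R.~G. Hanlon and E.~Mart\'inez-Pedroza, A subgroup theorem for
homological filling functions, \emph{Groups Geom. Dyn.} 10 (2016), 867--883.

\bibitem{HL} J.~A. Hillman and P.~A. Linnell, Elementary amenable groups of
finite Hirsch length are locally-finite by virtually-solvable, \emph{J. Austral.
Math. Soc. Ser. A} 52 (1992), 237--241.

\bibitem{JR} R.~Ji and B.~Ramsey, The isocohomological property, higher Dehn
functions, and relatively hyperbolic groups, \emph{Adv. Math.} 222 (2009),
255--280.

\bibitem{KR} M.~Kassabov and T.~R. Riley, The Dehn function of Baumslag's
metabelian group, \emph{Geom. Dedicata} 158 (2012), 109--119.

\bibitem{K86} P.~H. Kropholler, Cohomological dimension of soluble groups of
finite rank, \emph{J. Pure Appl. Algebra} 43 (1986), 281--287.

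\bibitem{K93} P.~H. Kropholler, On groups of type $(\mathrm{FP})_\infty$,
\emph{J. Pure Appl. Algebra} 90 (1993), 55--67.

\bibitem{KMN} P.~H. Kropholler, C.~Mart\'inez-P\'erez and B.~E.~A. Nucinkis,
Cohomological finiteness conditions for elementary amenable groups, \emph{J.
Reine Angew. Math.} 637 (2009), 49--62.

\bibitem{LR} J.~C. Lennox and D.~J.~S. Robinson, \emph{The theory of infinite
soluble groups}, Oxford Univ. Press, 2004.

\bibitem{Meyer} R.~Meyer, Combable groups have group cohomology of polynomial
growth, \emph{Q. J. Math.} 57 (2006), 241--261.

\bibitem{Milnor} J.~Milnor, Growth of finitely generated solvable groups,
\emph{J. Differential Geom.} 2 (1968), 447--449.

\bibitem{Riley} T.~R. Riley, Higher connectedness of asymptotic cones,
\emph{Topology} 42 (2003), 1289--1352.

\bibitem{Romankov} V.~Roman'kov, Polycyclic, metabelian or soluble of type
$(\mathrm{FP})_\infty$ groups with Boolean algebra of rational sets and
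biautomatic soluble groups are virtually abelian, \emph{Glasg. Math. J.} 60
(2018), 209--218.

\bibitem{SW} R.~Sauer and J.~Weis, Polynomial homological Dehn functions from
non-proper actions, arXiv:2606.25897.

\bibitem{Stammbach} U.~Stammbach, On the weak homological dimension of the group
algebra of solvable groups, \emph{J. London Math. Soc. (2)} 2 (1970), 567--570.

\bibitem{Wolf} J.~A. Wolf, Growth of finitely generated solvable groups and
curvature of Riemannian manifolds, \emph{J. Differential Geom.} 2 (1968),
421--446.

\bibitem{Young} R.~Young, Lipschitz connectivity and filling invariants in
solvable groups and buildings, \emph{Geom. Topol.} 18 (2014), 2375--2417.

\end{thebibliography}

\end{document}
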